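\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\we}{\mathsf e}
\newcommand{\wj}{\mathsf j}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bc}{\mathbf c}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Div}{div}
\newcommand{\proofstep}[1]{\smallskip\noindent\textit{#1}}

\begin{document}

\title[The Onsager Exponent in One Dimension]{The Onsager Exponent for the One-Dimensional Compressible Euler Equations}
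\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $1/3$ is the critical H\"older exponent of the velocity for entropy conservation in the one-dimensional Euler equations of a polytropic gas. Above this exponent the entropy is conserved, even if density and pressure are only assumed to be bounded above and below. For every smaller exponent there are continuous solutions whose entropy grows at a constant positive rate along every particle path. We also prove the corresponding statements for the energy of an adiabatic gas. The solutions are built by convex integration from sound waves, which thin entropy layers keep from breaking.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how rough the velocity of a one-dimensional gas flow must be before the flow can dissipate. The density $\rho$, velocity $u$ and pressure $p$ of a polytropic gas with exponent $\gamma>1$ satisfy
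\begin{equation}\label{mm}
\partial_t\rho+\partial_X(\rho u)=0,\qquad \partial_t(\rho u)+\partial_X(\rho u^2+p)=0,
\end{equation}
and we consider two ways of closing these equations. The \emph{complete Euler system} adds the conservation of energy,
\begin{equation}\label{en}
\partial_t\Big(\frac{\rho u^2}2+\frac p{\gamma-1}\Big)+\partial_X\Big[\Big(\frac{\rho u^2}2+\frac{\gamma p}{\gamma-1}\Big)u\Big]=0.
\end{equation}
The \emph{adiabatic Euler system} adds instead
\begin{equation}\label{ad}
\partial_t(\rho Z)+\partial_X(\rho Zu)=0,\qquad Z=p^{1/\gamma}/\rho .
\end{equation}
Up to a positive factor, $\log Z$ is the specific entropy, and for constant $Z$ the adiabatic system is the isentropic one. For smooth solutions \eqref{en} and \eqref{ad} are equivalent. Shocks destroy this equivalence: they produce entropy in the first model and dissipate energy in the second.

Onsager \cite{On} proposed a different source of dissipation, a cascade through all scales in a continuous flow, and predicted that it can operate exactly when the H\"older exponent of the velocity is at most $1/3$. For incompressible fluids, conservation above $1/3$ is proved in \cite{CET}, and the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} led to counterexamples below $1/3$ in \cite{Is,BDSV,GR}. For compressible fluids, Feireisl, Gwiazda, \'Swierczewska-Gwiazda and Wiedemann \cite{FGSW} proved conservation under Besov conditions on the density and the velocity. This was extended to the complete system in \cite{DE} and to general conservation laws in \cite{GMS}. As observed in \cite{FGSW}, shocks show that the Besov exponent is optimal. They say nothing about continuous flows.

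In three dimensions, H\"older continuous nonconservative isentropic flows were constructed by Giri and Kwon \cite{GK} for exponents below $1/7$, with the local energy inequality, and by Mao and Qu \cite{MQ} for exponents below $1/3$, without it. Both constructions rest on divergence-free shear flows, so that the cascade is the incompressible one. In one dimension there are no such flows. The velocity can oscillate only through sound waves, and these steepen into shocks. Indeed, continuous solutions of scalar laws in one dimension never dissipate \cite{Da}. Convex integration has reached one-dimensional systems only recently. Chen, Vasseur and Yu \cite{CVY} obtained non-unique continuous solutions for a class of $2\times2$ systems, and bounded solutions respecting an entropy are constructed in \cite{Kr,pS}.

We prove both halves of Onsager's prediction for one-dimensional gas dynamics, for every $\gamma>1$ and apart from the endpoint. By Theorem~\ref{rigid}, a solution of the complete system with $u\in C^\alpha$, $\alpha>1/3$, conserves entropy. Unlike in \cite{FGSW,DE,GMS}, no regularity of the thermodynamic variables is required. By Theorem~\ref{flex}, for each $\alpha<1/3$ there is a H\"older continuous solution with $u,p\in C^\alpha$ which satisfies the entropy inequality \emph{strictly, everywhere}. Thus sound can sustain a dissipative cascade up to the Onsager regularity, with no vorticity and no shocks. Both theorems have counterparts for the energy of the adiabatic system.

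The main obstacle is that, to reach the exponent $1/3$, each new wave must live much longer than its own breaking time. We achieve this by inserting into the gas a sparse array of thin, weak entropy layers. They reflect almost nothing, but they shift the harmonics of the wave against each other, and this stops the steepening. That a varying entropy or a layered medium can inhibit shocks is known from \cite{MRS,Pe,LY,TY,KR}. Here the effect is used at every scale of an iteration. The waves are found by the classical Stokes and WKB expansions (see \cite{Wh}). The linear step which prepares the error for them follows the ideas of gluing \cite{Is} and of Newton corrections \cite{GR,MQ}. We solve in the space direction, however, and we treat the local energy balance together with the stress.

\section{Mass Coordinates}\label{mass}

Let $\rho,u$ be bounded, with $\rho$ bounded away from zero, and let the continuity equation hold. Then $dx=\rho\,dX-\rho u\,dt$ defines locally a bi-Lipschitz change of variables $(t,X)\mapsto(t,x)$, which preserves H\"older classes. For bounded $F,W,D$ one has, in the sense of distributions,
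\[
\partial_t(\rho F)+\partial_X(\rho uF+W)=\rho D\quad\Longleftrightarrow\quad F_t+W_x=D;
\]
see \cite{Wa}. Put $v=1/\rho$ and $m=1/\gamma$, so that $Z=vp^m$. Then \eqref{mm} becomes the linear system
\begin{equation}\label{lin}
v_t=u_x,\qquad u_t+p_x=0,
\end{equation}
equation \eqref{ad} becomes $Z_t=0$, and \eqref{en} says that the left hand side of
\begin{equation}\label{gibbs}
\Big(\frac{pv}{\gamma-1}+\frac{u^2}2\Big)_t+(pu)_x=\frac{p^{1-m}}{1-m}\,(vp^m)_t
\end{equation}
vanishes. The identity \eqref{gibbs} holds for positive $v,p$ whenever \eqref{lin} holds, $u,p$ are Lipschitz and $v$ is Lipschitz in $t$. One returns to the variable $X$ by $dX=v\,dx+u\,dt$.

From now on $\nabla$, $\Div$ and $\Delta$ refer to both time and space, and so do all H\"older norms. We write $\nabla^\perp\Theta=(\Theta_x,-\Theta_t)$, so that $\Div\nabla^\perp=0$. We fix a radial mollifier $\zeta$ supported in the unit disc, and set $\zeta_\ell=\ell^{-2}\zeta(\cdot/\ell)$ and $f_\ell=\zeta_\ell*f$. We recall from \cite{CET} that, if $f$ and $f'$ oscillate by at most $A$ and $A'$ on the support of the kernel, then
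\begin{equation}\label{comm}
|(ff')_\ell-f_\ell f'_\ell|+\ell\,\big|\nabla\big((ff')_\ell-f_\ell f'_\ell\big)\big|\le CAA'.
\end{equation}
The bound for the first term also holds for mollification in time alone.

\section{An Onsager-type Statement in One Space Dimension}

\begin{theorem}\label{rigid}
Let $\rho,u,p$ solve \eqref{mm} in the sense of distributions on an open subset of $\R^2$. Assume that $\rho$ and $p$ lie between two positive constants and that $u\in C^\alpha$ with $1/3<\alpha<1$.
\begin{enumerate}
\item[(a)] If \eqref{en} holds, then $p\in C^\alpha_{\rm loc}$ and
\[
\partial_t(\rho F(Z))+\partial_X(\rho F(Z)u)=0
\]
for every continuous function $F$. In particular, the entropy is conserved.
\item[(b)] If \eqref{ad} holds and $p\in C^\alpha$, then \eqref{en} holds.
\end{enumerate}
\end{theorem}

\begin{proof}
All estimates are local. We begin with (a).

\proofstep{Regularity of the pressure.} For each constant $w$, linear combinations of \eqref{mm} and \eqref{en} give
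\begin{align*}
\partial_Xp&=-\partial_t[\rho(u-w)]-\partial_X[\rho u(u-w)],\\
\frac{(\partial_t+w\partial_X)p}{\gamma-1}&=-\partial_t\frac{\rho(u-w)^2}2-\partial_X\Big[\frac{\rho u(u-w)^2}2+\frac{\gamma p(u-w)}{\gamma-1}\Big].
\end{align*}
We mollify, evaluate at a point, and take for $w$ the value of $u$ at that point. This gives $|\nabla p_\ell|\le C\ell^{\alpha-1}$. The same is true with any test function in place of $\zeta$. Since $\partial_\ell\zeta_\ell$ is the divergence of the rescaling of $-z\zeta(z)$, it follows that $|\partial_\ell p_\ell|\le C\ell^{\alpha-1}$. Hence $|p-p_\ell|\le C\ell^\alpha$, and $p\in C^\alpha$.

\proofstep{Time increments of the mollified volume.} We pass to mass coordinates and apply \eqref{gibbs} to $v_\ell,u_\ell,p_\ell$. Comparison with the mollified energy equation gives
\begin{equation}\label{Zt}
(v_\ell p_\ell^m)_t=-(1-m)p_\ell^{m-1}(\partial_tr_1+\partial_xr_2),
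\end{equation}
where
\[
r_1=\frac{(pv)_\ell-p_\ell v_\ell}{\gamma-1}+\frac{(u^2)_\ell-u_\ell^2}2,\qquad r_2=(pu)_\ell-p_\ell u_\ell.
\]
By \eqref{comm}, $|r_1|\le C\ell^\alpha$ and $|r_2|+\ell|\nabla r_2|\le C\ell^{2\alpha}$. Therefore
\[
\big|\partial_t\big(v_\ell p_\ell^m+(1-m)p_\ell^{m-1}r_1\big)\big|\le C\ell^{2\alpha-1}.
\]
Choose $\ell=\ep^2$. Since $4\alpha-1>\alpha$, we obtain for $|t-t'|\le\ep$ that
\begin{equation}\label{vinc}
|v_\ell(t,x)-v_\ell(t',x)|\le C(\ep^\alpha+\ell^\alpha+\ep\ell^{2\alpha-1})\le C\ep^\alpha.
\end{equation}

\proofstep{A second regularization.} We now mollify $v_\ell,u_\ell,p_\ell$ in time alone, at the larger scale $\ep$, and call the results $\tilde v,\tilde u,\tilde p$. They satisfy \eqref{Zt} with new commutators $\tilde r_1,\tilde r_2$. These consist of the time averages of $r_1,r_2$ and of the commutators of the time mollification. By \eqref{comm} and \eqref{vinc}, $|\tilde r_1|+|\tilde r_2|\le C\ep^{2\alpha}$. Moreover $|\nabla\tilde p|\le C\ep^{\alpha-1}$, because $\tilde p_x=-\tilde u_t$. After an integration by parts, the action of $(\tilde v\tilde p^m)_t$ on a fixed test function is thus at most $C\ep^{3\alpha-1}$. As $\tilde v\tilde p^m\to Z$ in $L^1_{\rm loc}$, we conclude that $Z_t=0$, which proves (a).

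In case (b) we have $v=Z(x)p^{-m}$. We mollify $v,u,p$ in time alone. Then $|\tilde v\tilde p^m-Z|\le C\ep^{2\alpha}$, and the right hand side of \eqref{gibbs} for $\tilde v,\tilde u,\tilde p$ is a multiple of $\tilde p^{1-m}(\tilde v\tilde p^m-Z)_t$. It tends to zero in distributions as before.
\end{proof}

\section{Dissipation Below the Onsager Exponent}

Let $\T=\R/\Z$. Our main result is the following.

\begin{theorem}\label{flex}
Let $\gamma>1$, $0<\alpha<1/3$ and $T>0$. There is $\beta>0$ such that each of the following statements holds for some solution of \eqref{mm} with
\[
u,p\in C^\alpha([0,T]\times\T),\qquad \rho\in C^\beta([0,T]\times\T),
\]
which can be taken arbitrarily close to $(\rho,u,p)=(1,0,1)$ in the supremum norm.
\begin{enumerate}
\item[(a)] The energy equation \eqref{en} holds and, for a constant $c>0$,
\[
\partial_t(\rho\log Z)+\partial_X(\rho u\log Z)=c\rho .
\]
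\item[(b)] Equation \eqref{ad} holds, and the left hand side of \eqref{en} equals $-h(t)\rho$ for a smooth function $h>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The exponent in both parts of Theorem~\ref{rigid} is therefore optimal, even among continuous solutions satisfying the local entropy or energy inequality.
\item Regarded as plane waves, these are curl-free dissipative solutions in every space dimension.
\item Our exponent $\beta$ is small, and it tends to zero as $\alpha\to1/3$. We do not determine the threshold when the density is required to be as regular as the velocity. Variations of the entropy are essential for the construction, so it does not apply to constant $Z$.
\end{enumerate}
\end{remark}

\subsection{The iteration}\label{setup}
We fix $\alpha\in(0,1/3)$. It suffices to construct solutions with $u,p\in C^{\alpha'}$ for all $\alpha'<\alpha$.

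\proofstep{Parameters.} We take $b>1$ close to $1$, and then $\lambda_0$ large. Set
\[
\eta=(b-1)^2,\quad\beta=\eta/2,\qquad \lambda_q=\lambda_0^{b^q},\quad a_q=\lambda_q^{-\alpha},\quad\sigma_q=\lambda_q^{-\eta},
\]
and let $1/\tau_q$ be the least even integer not smaller than $a_q\lambda_q/\sigma_q^4$. The $q$-th wave has frequency $\lambda_q$ and amplitude $a_q$, and $\tau_q$ is slightly less than its breaking length. In the passage from $q$ to $q+1$ we abbreviate
\begin{gather*}
a=a_{q+1},\quad\lambda=\lambda_{q+1},\quad\sigma=\sigma_{q+1},\quad d=\tau_{q+1},\quad\mu=\sigma\lambda,\\
\tau=\tau_q,\quad\nu=\lambda_q/\sigma_q,\quad\ep=(a\lambda\tau)^{-1},\quad\delta=\sigma_q^3a_{q+2}^2 .
\end{gather*}
Our choices ensure that
\begin{gather}
\sigma^{-6}\ep a^2\le\delta,\qquad(a^2\nu\tau)^2\le\delta,\qquad a\nu\tau\le\sigma^5,\label{par1}\\
a\le\sigma^4\ep,\qquad\tau\le\delta,\qquad a^2\le\delta\nu\tau.\label{par2}
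\end{gather}
Indeed, up to bounded factors the quotient of the two sides of each inequality is a power of $\lambda_q$. In \eqref{par1} the exponents are
\[
(b-1)(2\alpha b+\alpha-1)+(6b+7)\eta,\qquad(2\alpha-3)\eta,\qquad-\alpha(b-1)+(5b-3)\eta .
\]
They are negative for $b$ close to $1$, the first one because $\alpha<1/3$. In \eqref{par2} the exponents tend to $-\alpha$, $3\alpha-1$ and $-\alpha$ as $b\to1$. We note the consequence $\nu/\lambda\le\ep\le\sigma^6$. We also fix an integer $M\ge1+3/\eta$, so that $\sigma^{M-1}\le\ep$.

\proofstep{Notation.} Constants never depend on $q$ or $\lambda_0$. We write $A\lesssim Y$ if $A\le C_\iota\lambda_q^\iota Y$ for every $\iota>0$. With $\|\cdot\|$ the supremum norm, $f=O(Y)$ means $\|f\|\lesssim Y$, and
\[
f\in O_\nu(Y)\quad\text{means}\quad\|\nabla^kf\|\lesssim Y\nu^k\ \text{ for every }k\ge0,
\]
with constants depending on $k$. We say that $f$ \emph{has frequency $\nu$} if $f\in O_\nu(\lambda_q^C)$ for some $C$. The inequality $\|\nabla^kf\|\le C_n\|f\|^{1-k/n}\|\nabla^nf\|^{k/n}$, with $n$ large, shows that
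\begin{equation}\label{interp}
f\text{ has frequency }\nu,\quad f=O(Y),\quad Y\ge\lambda_q^{-C}\quad\Longrightarrow\quad f\in O_\nu(Y).
\end{equation}
Thus it will usually be enough to estimate supremum norms.

\proofstep{The medium.} Fix an even function $K\in C_c^\infty(-1,1)$, $K\ne0$. We define $1$-periodic functions $\kappa_q(x)$, starting from $\kappa_0=1$. Given $\kappa=\kappa_q$, define points $x_n$, $n\in\Z$, by
\begin{equation}\label{xn}
\lambda\int_0^{x_n}\kappa^{1/4}\,dx=nP,\qquad P=\lambda d\int_0^1\kappa^{1/4}\,dx,
\end{equation}
and put
\[
\kappa_{q+1}=\kappa+\cK'',\qquad\cK(x)=\sigma\mu^{-2}\sum_nK\big(\mu\kappa(x_n)^{1/2}(x-x_n)\big).
\]
The number $P$ is comparable to $\sigma^4/a$, so $1/P\le C\ep$. The new layers have width of order $1/\mu$, which is much less than their spacing $d$. The $k$-th derivative of $\kappa_j-\kappa_{j-1}$ is at most $C_k\sigma_j\lambda_j^k$. Hence $\kappa_q\in O_{\lambda_q}(1)$, and $\kappa_q$ converges in $C^\beta$ and stays close to $1$ in that norm.

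An interval $I$ of length $2\tau$ meets a bounded number of layers of each generation $j\le q$. These contribute at most $C\sigma_j\min(1,\lambda_j\tau)\le C\sigma_j(\lambda_j\tau)^\beta$ to the variation of $\kappa_q$ on $I$. Therefore
\begin{equation}\label{TV}
\int_I|\kappa_q'|\,dx\le C\tau^\beta\le C\sigma_q^{1/3},\qquad\int_I|\kappa_q''|\,dx\le C\nu .
\end{equation}

\proofstep{Approximate solutions.} We will choose two functions $s(t)$ and $h(t)$ on $\R$, small and with bounded derivatives, which stay fixed during the iteration. Given $\kappa=\kappa_q$ and $v,u,p$, set
\begin{gather*}
V=\kappa e^sp^{-m},\qquad r=v-V,\qquad H=\frac{pV}{1-m},\qquad E=H-pv+\frac{u^2}2,\\
G=(me^sp^{-m-1})^{1/2},\qquad g=\kappa^{1/2}G,\qquad\Gamma=\frac{m+1}{2p},\\
L_\pm=\partial_x\pm g\partial_t,\qquad\Box=\partial_x^2-g^2\partial_t^2 .
\end{gather*}
Here $1/g$ is the sound speed. As functions of $p$, we have $H_p=V$, $V_p=-g^2$ and $V_{pp}=2\Gamma g^2$. If $r=0$, then $Z=\kappa e^s$ and $E=pv/(\gamma-1)+u^2/2$.

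A \emph{state of level $q$} is a smooth solution $v,u,p$ of \eqref{lin} on $\R\times\T$ with $\int_\T v\,dx=1$, together with a vector field $R$ such that
\begin{equation}\label{state}
E_t+(pu)_x+\Div R=-h.
\end{equation}
We always assume that $\|u\|_{C^\beta}+\|p-1\|_{C^\beta}$ is below a small constant depending on $\gamma$. This assumption is verified in Section~\ref{end}. Direct differentiation shows that \eqref{state} is equivalent to
\begin{equation}\label{divR}
\Div R=rp_t-Hs'-h.
\end{equation}
We write $R\equiv R'$ if $\Div R=\Div R'$. In this case $R$ may be replaced by $R'$.

All perturbations have the form
\begin{equation}\label{pert}
(v,u,p)\longmapsto(v+\phi_{xx},\,u+\phi_{xt},\,p-\phi_{tt})
\end{equation}
with $\phi$ periodic in $x$. This preserves \eqref{lin} and the mean of $v$. The principal linear change of $(E,pu)$ is $\cM\phi=(u\phi_{xt}-p\phi_{xx},\,p\phi_{xt}-u\phi_{tt})$. For any smooth $\tilde u,\tilde p$,
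\begin{equation}\label{M}
\big|\cM\phi-\nabla^\perp(\tilde u\phi_t-\tilde p\phi_x)\big|\le C\big(|u-\tilde u|+|p-\tilde p|\big)|\nabla^2\phi|+C\big(|\nabla\tilde u|+|\nabla\tilde p|\big)|\nabla\phi|.
\end{equation}

A state of level $q$ is \emph{good} if
\[
\|r\|+\|R\|\le\sigma_qa_{q+1}^2,\qquad\|\nabla u\|+\|\nabla p\|\le\sigma_q^3/\tau_q,\qquad\|\nabla^M(v,u,p)\|\le\lambda_q^{M+1}.
\]
It is \emph{prepared} if
\begin{equation}\label{prep1}
v,u,p\in O_\nu(1),\qquad\nabla u,\nabla p\in O_\nu(\sigma_q^3/\tau),
\end{equation}
and there are functions $A_\pm$, with $A_\pm/a^2$ between two fixed positive constants, such that
\begin{gather}
A_\pm\in O_\nu(a^2),\qquad L_\pm A_\pm\in O_\nu(a^2/\tau),\label{prep2}\\
r=\Gamma\we+O(\delta),\qquad R=(\we,\wj)+O(\delta).\label{prep3}
\end{gather}
Here and below,
\[
\we=g(A_++A_-),\qquad\wj=A_+-A_- .
\]
These are the energy density and flux of two sound waves which carry the fluxes $A_\pm$ to the right and to the left. In a prepared state the errors are exactly those that such waves can cancel.

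\begin{proposition}\label{A}
A good state of level $q$ can be changed into a prepared state of level $q$, in such a way that $u,p$ change by $O(a)$ and $\nabla u,\nabla p$ by $O(a\lambda)$.
\end{proposition}

\begin{proposition}\label{B}
A prepared state of level $q$ can be changed into a good state of level $q+1$, in such a way that $u,p$ change by $O(a)$ and $\nabla u,\nabla p$ by $O(a\lambda)$.
\end{proposition}

The definition of a good state contains no implicit constants, so constants do not accumulate when the two propositions are alternated.

\subsection{Proof of Theorem~\ref{flex}}\label{end}
Let $f\colon\R\to[1,3]$ be smooth, with bounded derivatives and with $f'=-1/T$ on $[0,T]$. We start at level $0$ with $v=1$, $u=0$, $p=p(t)$, $R=(\we(t),0)$ and $A_\pm=\we/(2g)$.

For (a), we take $h=0$ and $s=-a_1^2f$, and we determine $p$ and $\we$ by
\[
p=1+\tfrac12(3-\gamma)\we,\qquad s=\log(1-\Gamma\we)+m\log p .
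\]
The last expression vanishes at $\we=0$ and has derivative $-(1-m)$ there. Thus $\we$ is well defined and comparable to $a_1^2$. The second relation says that $r=\Gamma\we$. Together with the first one it gives $E+\we=1/(\gamma-1)$, so that \eqref{state} holds.

For (b), we take $s=0$, $p=1+a_1^2f$, $\we=(1-p^{-m})/\Gamma$ and $h=-(E+\we)'$. Again $r=\Gamma\we$ and \eqref{state} holds. At $p=1$ we have $dE/dp=0$ and $d\we/dp>0$. Hence $\we$ is comparable to $a_1^2$, and $h>0$ on $[0,T]$.

In both cases the state is prepared. We apply Propositions~\ref{B} and~\ref{A} alternately. At level $q$, the changes of $u,p$ have $C^{\alpha'}$ norm $\lesssim\lambda_{q+1}^{\alpha'-\alpha}$. For $\alpha'<\alpha$ these are summable, and the sum tends to zero as $\lambda_0\to\infty$. Taking $\alpha'=\beta$, we see inductively that the standing smallness assumption is never violated.

Thus $u,p$ converge in $C^{\alpha'}$, the functions $\kappa_q$ converge in $C^\beta$ to some $\kappa_\infty$, and $r,R\to0$ uniformly. The limit solves \eqref{lin} and
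\[
vp^m=\kappa_\infty(x)e^{s(t)},\qquad\Big(\frac{pv}{\gamma-1}+\frac{u^2}2\Big)_t+(pu)_x=-h .
\]
By Section~\ref{mass} this is the assertion, with $c=a_1^2/T$ in case (a). The period in $X$ is $\int_\T v\,dx=1$.\qed

\subsection{Two linear tools}
Let $\cG_\ell$ be the radial function, supported in the disc of radius $\ell$, for which $\Delta\cG_\ell*f=f-f_\ell$. It has a logarithmic singularity at the origin. For $1/\nu\le\ell\le1$,
\begin{equation}\label{green}
f\in O_\nu(Y)\quad\Longrightarrow\quad\nabla^k\cG_\ell*f\in O_\nu(\ell^{2-k}Y),\qquad k=0,1,2.
\end{equation}
For $k\le1$ this follows from the $L^1$ norm of the kernel. For $k=2$ one splits the singular integral at radius $1/\nu$ and loses a logarithm, which the notation absorbs. Every vector field satisfies
\begin{equation}\label{reg}
R\equiv R_\ell+\nabla\cG_\ell*\Div R,\qquad\|\nabla\cG_\ell*\Div R\|\le C\ell\|\Div R\|.
\end{equation}

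Next, let $\chi_j(x)=\chi(x/\tau-j)$, where $0\le\chi\in C_c^\infty(-\frac23,\frac23)$ and $\sum_j\chi_j^2=1$. Define $\tilde\chi_j$ likewise from a function $\tilde\chi\in C_c^\infty(-1,1)$ which equals $1$ on $[-\frac34,\frac34]$. Put $I_j=[(j-1)\tau,(j+1)\tau]$.

\begin{lemma}\label{solve}
Let $g$ lie between two positive constants, with $g\in O_\nu(1)$, $g_t\in O_\nu(1/\tau)$ and $\int_{I_j}\|\nabla g(\cdot,x)\|\,dx\le C$. Let $f$ have frequency $\nu$, and suppose that $\int_{I_j}\|f(\cdot,x)\|\,dx\lesssim\tau Y$ for all $j$, where $Y\ge\lambda_q^{-C}$.
\begin{enumerate}
\item[(a)] The solution of $L_\pm\psi_j=f$ with $\psi_j(\cdot,j\tau)=0$ satisfies $\tilde\chi_j\psi_j\in O_\nu(\tau Y)$.
\item[(b)] There are $\phi,\Psi,f_0$ such that $\Box\phi=f+\Psi_x+f_0$ and
\[
\nabla\phi,\Psi\in O_\nu(\tau Y),\qquad\nabla\Psi,f_0\in O_\nu(Y),\qquad\nabla f_0\in O_\nu(Y/\tau).
\]
If $f=O(Y)$, then also $\Box\Psi\in O_\nu(Y/\tau)$.
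\end{enumerate}
The same statements hold with $(\lambda,d)$ in place of $(\nu,\tau)$.
\end{lemma}

\begin{proof}
In (a), the supremum bound follows by integration along characteristics. For (b), we solve $\Box\phi_j=f$ on $\R\times I_j$ with zero Cauchy data at $x=j\tau$. We have
\begin{equation}\label{fact}
L_\pm L_\mp=\Box\mp(L_\pm g)\partial_t,\qquad2g\partial_t=L_+-L_-.
\end{equation}
Gronwall's inequality in $x$, applied to $\|L_+\phi_j(\cdot,x)\|+\|L_-\phi_j(\cdot,x)\|$, gives $|\nabla\phi_j|\lesssim\tau Y$. Hence $|\phi_j|\lesssim\tau^2Y$. The functions
\[
\phi=\sum_j\chi_j^2\phi_j,\qquad\Psi=2\sum_j(\chi_j^2)'\phi_j,\qquad f_0=-\sum_j(\chi_j^2)''\phi_j
\]
satisfy the identity and the supremum bounds.

By \eqref{interp}, it remains to check that the solutions have frequency $\nu$. We differentiate either equation $k$ times in $t$. The term with one derivative on $g$ is absorbed by Gronwall's inequality. The other terms are controlled by induction on $k$, since $\tau\|\partial_t^ig\|\lesssim\nu^{i-1}$. Derivatives in $x$ are then read off from the equations.
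\end{proof}

By \eqref{TV}, the hypotheses on $g$ hold whenever \eqref{prep1} does. Since $1/\tau$ and $1/d$ are even integers, all sums over $j$, or over all $j$ of one parity, are periodic in $x$.

\subsection{Proof of Proposition~\ref{A}}\

\proofstep{Regularization.} We convolve $v,u,p$ at scale $1/\nu$ with a compactly supported kernel of integral one whose moments of orders $1,\dots,M-1$ vanish. This changes them by at most $C\lambda_q^{M+1}\nu^{-M}\le C\lambda_q^{-2}$. We subtract the change of $(E,pu)$ from $R$. Now \eqref{prep1} holds, and by \eqref{interp}, \eqref{divR} and $\tau\le a^2$,
\[
r\in O_\nu(\sigma_qa^2),\qquad R=O(\sigma_qa^2),\qquad\Div R\in O_\nu(a^2/\tau).
\]

\proofstep{The linearized problem.} We call $\bc=(\phi,A_+,A_-)$ a \emph{control} if \eqref{prep2} holds, $\nabla^2\phi\in O_\nu(a^2\nu\tau)$ and $\Box\phi\in O_\nu(a^2)$. We put
\[
\cL_0\bc=\Box\phi-\Gamma\we,\qquad\cL\bc=\cM\phi+(\we,\wj).
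\]
Our aim is a control with $A_\pm$ comparable to $a^2$ such that
\begin{equation}\label{goal}
r+\cL_0\bc=O(\delta),\qquad R-\cL\bc\equiv O(\delta).
\end{equation}
From \eqref{lin} and $v_t+g^2p_t=r_t+Vs'$ we find
\[
\Div\cL\bc=-p_t\Box\phi-(r_t+Vs')\phi_{tt}+g_t(A_++A_-)+L_+A_+-L_-A_- .
\]
Since $a\nu\tau\le1$, every control satisfies
\begin{equation}\label{divL}
\Div\cL\bc\in O_\nu(a^2/\tau).
\end{equation}
If $w$ is a smooth function of $\kappa,s,u,p$, then $w$ is bounded in $C^\beta$. For every $\ell\le1$ we therefore have
\begin{equation}\label{coef}
w-w_\ell=O(\ell^\beta),\qquad\nabla w_\ell\in O_{1/\ell}(\ell^{\beta-1}).
\end{equation}

\proofstep{A positive control.} Let $c_m=2m/(m+1)$, so that $g^2=c_m\Gamma V$. We define $\bc^0$ by
\[
\phi=-\tfrac12a^2t^2,\qquad A_\pm=\tfrac12a^2\big(c_m(V/g)_\tau\mp(1+c_m)u\big),
\]
where the index $\tau$ denotes mollification. These $A_\pm$ are comparable to $a^2$, because $u$ is small. By \eqref{coef}, $\we=c_ma^2V+O(a^2\tau^\beta)$. Hence
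\[
\cL_0\bc^0=O(\sigma_q^{1/3}a^2),\qquad\cL\bc^0=c_ma^2(v,-u)+O(\sigma_q^{1/3}a^2),
\]
and the field $(v,-u)$ is divergence-free.

\proofstep{One step of approximation.} Set $\ell=\sigma_q^{1/6}$. Suppose that $\delta\le Y\le\sigma_q^{1/3}a^2$ and
\[
\hat r\in O_\nu(Y),\qquad\hat R\equiv O(Y),\qquad\Div\hat R\in O_\nu(a^2/\tau).
\]
We claim that there is a control with
\begin{equation}\label{step}
A_\pm=O(Y/\ell),\qquad\hat r+\cL_0\bc\in O_\nu(\ell^\beta Y),\qquad\hat R-\cL\bc\equiv O(\ell^\beta Y).
\end{equation}
We use \eqref{reg} and \eqref{green} at the scale $\tau Y/a^2$, which is at least $1/\nu$ by \eqref{par2}. This gives $\hat R\equiv(f_1,f_2)$ with $f_i\in O_\nu(Y)$ and $\nabla f_i\in O_\nu(a^2/\tau)$. We then treat three ranges of frequencies in turn.

For the high frequencies, Lemma~\ref{solve}(b) gives $\Box\phi_1=-\hat r+\Psi_x+f_0$. The function $F=f_0-\Gamma f_1$ satisfies $F\in O_\nu(Y)$ and $\nabla F\in O_\nu(a^2/\tau)$.

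For the intermediate frequencies, put
\[
U=\cG_\ell*F,\qquad\phi_2=(g^{-2})_\ell\,U,\qquad\Theta_2=\big((1+g^{-2})/\Gamma\big)_\ell\,U_x.
\]
By \eqref{green} and \eqref{coef}, we have $\nabla\phi_2\in O_\nu(\ell Y)$, $\nabla^2\phi_2,\nabla\Theta_2\in O_\nu(Y)$, $\nabla^2\Theta_2\in O_\nu(a^2/\tau)$, and
\[
\Box\phi_2-\Gamma\partial_x\Theta_2=-U_{tt}-U_{xx}+O(\ell^\beta Y)=F_\ell-F+O(\ell^\beta Y).
\]

For the low frequencies, define $\Theta_3$ by $\Theta_3(t,0)=0$ and
\[
\partial_x\Theta_3=F_\ell\,(1/\Gamma)_\ell-w(t)\,(g^2/\Gamma)_\ell,
\]
where $w(t)$ is chosen to make the mean of the right hand side over $\T$ vanish. Then $w,\Theta_3,\partial_x\Theta_3\in O_{1/\ell}(Y)$. If $\phi_3(t)$ solves $\phi_3''=w$, then
\[
\Box\phi_3-\Gamma\partial_x\Theta_3=-F_\ell+O(\ell^\beta Y),\qquad\cM\phi_3=(0,-uw).
\]

Now let $\phi=\phi_1+\phi_2+\phi_3$, and define $A_\pm=\frac12(\we/g\pm\wj)$ by
\[
(\we,\wj)=\Gamma^{-1}\nabla^\perp\Psi+(\we_*,\wj_*),\qquad(\we_*,\wj_*)=(f_1,f_2+uw)+\nabla^\perp(\Theta_2+\Theta_3).
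\]
Adding the three identities for $\Box\phi_i$ gives the bound for $\hat r+\cL_0\bc$ in \eqref{step}. We use \eqref{M} with $(\tilde u,\tilde p)=(u,p)$ for $\phi_1$ and with $(u_\ell,p_\ell)$ for $\phi_2$, and obtain $\cM(\phi_1+\phi_2)\equiv O(\ell^\beta Y)$. Also $\Gamma^{-1}\nabla^\perp\Psi=\nabla^\perp(\Psi/\Gamma)+O(\sigma_q^3Y)$. This proves the bound for $\hat R-\cL\bc$.

It remains to secure \eqref{prep2}. We have
\[
A_\pm=\frac{L_\mp\Psi}{2g\Gamma}+\frac{\we_*}{2g}\pm\frac{\wj_*}2,
\]
where $\we_*\in O_\nu(Y)$, $\wj_*\in O_\nu(Y/\ell)$ and $\nabla\we_*,\nabla\wj_*\in O_\nu(a^2/\tau)$. By \eqref{fact} and the bound for $\Box\Psi$,
\[
L_\pm A_\pm-\kappa'W_\pm\in O_\nu(a^2/\tau)\qquad\text{for some }W_\pm\in O_\nu(Y).
\]
We apply Lemma~\ref{solve}(a) to $f=\kappa'W_\pm$ and subtract $\sum_j\chi_j^2\psi_j$ from $A_\pm$. By \eqref{TV} this correction lies in $O_\nu(\sigma_q^{1/3}Y)$, so it does not affect \eqref{step}. After it \eqref{prep2} holds, and the claim is proved.

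\proofstep{Conclusion.} We start from $\hat r=r+\cL_0\bc^0$, $\hat R=R-\cL\bc^0$ and $Y=\sigma_q^{1/3}a^2$, and apply \eqref{step} repeatedly. This is allowed by \eqref{divL}. Each step gains the factor $\lambda_q^{-\eta\beta/6}$, so \eqref{goal} is reached after a number of steps independent of $q$ and $\lambda_0$. The steps change $A_\pm$ by $O(\sigma_q^{1/6}a^2)$ in total, so $A_\pm$ remain comparable to $a^2$.

Finally we perform the perturbation \eqref{pert} with the resulting $\phi$. By Taylor's formula, $r$ changes by $\Box\phi$ and $(E,pu)$ changes by $\cM\phi$, up to errors bounded by
\[
C|\nabla^2\phi|\big(|\nabla^2\phi|+|r|\big)\lesssim(a^2\nu\tau)^2\le\delta .
\]
The coefficients $g$ and $\Gamma$ change by $O_\nu(a^2\nu\tau)$. This changes $\we$ and $\Gamma\we$ by $O(\delta)$, and $L_\pm A_\pm$ by $O_\nu(a^4\nu^2\tau)\subset O_\nu(a^2/\tau)$. Thus \eqref{prep2} and \eqref{prep3} hold for the new state. Since $a^2\nu\tau\le a$ and $a^2\nu^2\tau\le\sigma^{10}/\tau$, we also obtain \eqref{prep1} and the bounds for the changes of $u$ and $p$.\qed

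\subsection{Sound waves in a layered medium}
We next construct the profile of the new wave in the fast variable $y$. It has two phases, because waves belonging to neighbouring intervals $I_j$ overlap. Let
\[
k_*(y)=1+\sigma\sum_{n\in\Z}K''(\sigma(y-nP)),
\]
and call $\{y:\operatorname{dist}(y,P\Z)\ge1/\sigma\}$ the \emph{bulk}. The parameters are amplitudes $\varrho\in\R^2$ and wave numbers $\omega\in\R^2$. We assume that $|\varrho|,\omega_1,\omega_2$ lie in a fixed compact subset of $(0,\infty)$, and that $\omega_2/\omega_1$ is close to $\sqrt2$, depending on $M$. In particular, $n\cdot\omega$ stays away from zero for $n\in\Z^2$ with $0<|n|\le2M$. We write $D=\omega\cdot\partial_\vartheta$ for $\vartheta\in(\R/2\pi\Z)^2$. In this subsection $O(\cdot)$ has its usual meaning.

\begin{lemma}\label{profile}
There are a vector $\varpi(\varrho,\omega)\in\R^2$ and a real function
\[
\Phi=\sum_{0<|n|\le M}C_n(y,\varrho,\omega)e^{in\cdot\vartheta},
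\]
which is $P$-periodic in $y$, with the following properties. The functions $P\varpi$ and $C_n$ are uniformly bounded, and so are all their derivatives. In the bulk each derivative in $y$ gains a factor $1/P$. If $n_l\ne0$ and $\varrho_l=0$, then $C_n=0$. Moreover,
\begin{align}
(\partial_y-D)^2\Phi-k_*D^2\Phi&=O(\sigma^M+1/P)&&\text{for all }y,\label{P1}\\
-2D(\partial_y+\varpi\cdot\partial_\vartheta)\Phi&=a\big((D^2\Phi)^2-|\varrho|^2\big)+O(a\sigma^{M-1})&&\text{in the bulk}.\label{P2}
\end{align}
\end{lemma}

\begin{proof}
All estimates in this proof persist under differentiation in the parameters.

\proofstep{Linear waves.} For $\xi$ in a compact subset of $\R\setminus\{0\}$ define
\[
Q_0=k_*^{1/2},\qquad Q_{j+1}=\big(k_*+\xi^{-2}Q_j^{1/2}(Q_j^{-1/2})''\big)^{1/2}.
\]
These functions are even and $P$-periodic, and they equal $1$ in the bulk. Each derivative in $y$ gains a factor $\sigma$, so $Q_{j+1}-Q_j=O(\sigma^{2j+3})$ by induction. With $Q=Q_M$, the function $U=Q^{-1/2}\exp(-i\xi\int_0^yQ)$ satisfies
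\begin{equation}\label{WKB}
U''+\xi^2k_*U=\xi^2(Q_{M+1}^2-Q_M^2)U=O(\sigma^M).
\end{equation}
Put
\[
\varpi^0(\xi)=\frac\xi P\int_0^P(Q-1)\,dy=O(1/P),\qquad B_\xi(y)=U(y)e^{i(\xi+\varpi^0(\xi))y}.
\]
Then $B_\xi$ is $P$-periodic and $B_\xi(-y)=B_{-\xi}(y)=\overline{B_\xi(y)}$. In the bulk, $|B_\xi|=1$ and $B_\xi'=i\varpi^0(\xi)B_\xi$.

On a layer, which has length $2/\sigma$, we have $Q=k_*^{1/2}+(2\xi^2)^{-1}k_*^{-1/4}(k_*^{-1/4})''+O(\sigma^5)$. An integration by parts gives
\[
P\varpi^0(\xi)=c_0\xi-\sigma^3\big(c_1/\xi+O(\sigma)\big),\qquad c_1=\frac1{32}\int(K''')^2>0,
\]
with $c_0$ independent of $\xi$. The detuning $\Omega_n=\varpi^0(n\cdot\omega)-\sum_ln_l\varpi^0(\omega_l)$ therefore satisfies
\[
P\Omega_n=-c_1\sigma^3\Big(\frac1{n\cdot\omega}-\frac{n_1}{\omega_1}-\frac{n_2}{\omega_2}+O(\sigma)\Big).
\]
For $\omega_2=\sqrt2\,\omega_1$, the main term vanishes only if $n_1^2+n_2^2+3n_1n_2/\sqrt2=1$, that is, only if $|n|=1$. Hence $|P\Omega_n|$ is comparable to $\sigma^3$ for $1<|n|\le M$, while $\Omega_n=0$ for $|n|=1$.

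\proofstep{The Stokes expansion.} Let $z_l=\varrho_le^{i\vartheta_l}$. Each monomial $\mathfrak m$ in $z,\bar z$ is a multiple of some $e^{in\cdot\vartheta}$, and we then write $\xi=n\cdot\omega$. We seek
\[
\Phi=\sum_{\mathfrak m}c_{\mathfrak m}(y)B_\xi(y)\,\mathfrak m,\qquad\varpi_l=-\varpi^0(\omega_l)+\tilde\varpi_l .
\]
The sum is over monomials of degree at most $M$ with $n\ne0$. The $\tilde\varpi_l$ are real polynomials in $|z_1|^2,|z_2|^2$ without constant term. We require $c_{\mathfrak m}$ to be $P$-periodic, with $c_{\mathfrak m}(-y)=c_{\bar{\mathfrak m}}(y)=\overline{c_{\mathfrak m}(y)}$, and we take $c_{z_l}=1/(\sqrt2\,\omega_l^2)$. Writing $\langle\cdot\rangle$ for the mean in $\vartheta$, we solve
\begin{equation}\label{stokes}
\sum_{\mathfrak m}-2i\xi B_\xi\big(c_{\mathfrak m}'+i(\Omega_n+n\cdot\tilde\varpi)c_{\mathfrak m}\big)\mathfrak m=a\big((D^2\Phi)^2-\langle(D^2\Phi)^2\rangle\big)
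\end{equation}
for all $y$, up to terms of degree greater than $M$. We show by induction on $j\ge2$ that $c_{\mathfrak m}=O(\sigma^{j-1})$ in degree $j$, and that the coefficients of $\tilde\varpi$ of degree $j-1$ are $O(a\sigma^{j-2})$.

For a monomial of degree $j$, the terms already determined contribute a periodic function $F=O(a\sigma^{j-2})$ with $F(-y)=\overline{F(y)}$. If $|n|>1$, the equation is $c_{\mathfrak m}'+i\Omega_nc_{\mathfrak m}=iF$. Its unique periodic solution is
\[
c_{\mathfrak m}(y)=\frac i{e^{iP\Omega_n}-1}\int_0^Pe^{i\Omega_ny'}F(y+y')\,dy'=O(\sigma^{-3}Pa\,\sigma^{j-2})=O(\sigma^{j-1}),
\]
and it has the required symmetries by uniqueness. If $|n|=1$, we may assume after conjugation that $\mathfrak m$ is $z_l$ times a monomial in $|z_1|^2,|z_2|^2$. The equation is then $c_{\mathfrak m}'=i(F-wc_{z_l})$, where $w$ is the coefficient of $\mathfrak m/z_l$ in $\tilde\varpi_l$. The mean of $F$ is real, so we can choose a real $w$ for which the right hand side has mean zero. We integrate with $c_{\mathfrak m}(0)=0$. This completes the induction.

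The differential equations give $c_{\mathfrak m}',c_{\mathfrak m}''=O(1/P)$, as well as the asserted bounds for all derivatives in $y$. With \eqref{WKB} this proves \eqref{P1}. The discarded terms in \eqref{stokes} are $O(a\sigma^{M-1})$. So \eqref{P2} holds with $\langle(D^2\Phi)^2\rangle$ in place of $|\varrho|^2$.

\proofstep{Normalization.} We apply $D$ to this last equation, multiply by $D^2\Phi$ and average. This gives $\partial_y\langle(D^2\Phi)^2\rangle=O(a\sigma^{M-1})$ in the bulk. There the mean is thus within $O(\sigma^M)$ of its value at $y=P/2$, which is $|\varrho|^2+O(\sigma)$. By the implicit function theorem we can multiply $\varrho$, in both $\Phi$ and $\varpi$, by a smooth factor $1+O(\sigma)$ so that this value becomes exactly $|\varrho|^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{B}}
Here $\kappa,V,H,G,g,\Gamma$ refer to the given prepared state, and $k=\kappa_{q+1}/\kappa$. Suppose that we replace $\kappa$ by $\kappa_{q+1}$ and perform \eqref{pert} with $\phi_{tt},\phi_{xt}=O(a)$. By Taylor's formula, \eqref{prep3} and $a^3\le\delta$, the new scalar error is
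\begin{equation}\label{newr}
r^{\rm new}=\mathcal F(\phi)+O(\delta),\qquad\mathcal F(\phi)=\phi_{xx}-kg^2\phi_{tt}-(k-1)V-k\Gamma g^2\phi_{tt}^2+\Gamma\we .
\end{equation}
We build $\phi$ as a sum of five terms, each of frequency $\lambda$.

\proofstep{The layers.} Let $\cE=\bigcup_n\{|x-x_n|\le4/\mu\}$. Outside $\cE$ we have $k=1$. Put $\phi^0=\cK V/\kappa$. Since $\cK'=O(1/\lambda)$, $\cK=O(1/(\lambda\mu))$ and $\nabla(V/\kappa)\in O_\nu(1/\tau)$,
\begin{equation}\label{phi0}
|\phi^0_{xx}-(k-1)V|+|\phi^0_{xt}|+|\phi^0_{tt}|+\tau^{-1}|\nabla\phi^0|\lesssim\ep a\,1_\cE .
\end{equation}
Let $\chi_*\in C_c^\infty(-4,4)$ take values in $[0,1]$ and equal $1$ on $[-2,2]$. We define the fast variable by
\[
y(x)=\lambda\int_0^x\kappa^{1/4}+\lambda\sum_n\chi_*(\mu(x-x_n))\int_{x_n}^x\big(\kappa(x_n)^{1/2}-\kappa^{1/4}\big).
\]
By \eqref{xn}, $y=nP+\lambda\kappa(x_n)^{1/2}(x-x_n)$ on the \emph{cores} $|x-x_n|\le2/\mu$. Outside the cores $y(x)$ lies in the bulk, and outside $\cE$ we have $y'=\lambda\kappa^{1/4}$. Everywhere $k=k_*(y)+O(\nu/\mu)$. The purpose of these choices is to make the profile equations independent of $\kappa$, whose gradient is much larger than $1/\tau$.

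\proofstep{The phases.} We describe the wave moving to the right. For $l=1,2$ set
\[
\varrho_l=\Big(\frac{\Gamma^2A_+}{a^2G}\Big)^{1/2}\sum_{j\equiv l\ (2)}\chi_j .
\]
Then $|\varrho|^2=\Gamma^2A_+/(a^2G)$, $\varrho\in O_\nu(1)$ and $L_+\varrho\in O_\nu(1/\tau)$.

With $\psi_j$ as in Lemma~\ref{solve}(a), let $\mathcal T_lf=\sum_{j\equiv l\,(2)}\tilde\chi_j\psi_j$. Thus $L_+\mathcal T_lf=f$ near the support of $\varrho_l$. Put $\omega^0=(1,\sqrt2)$ and
\[
\theta_l^{(0)}=\omega_l^0\,(t-\mathcal T_lg),\qquad\theta_l^{(i+1)}=\theta_l^{(0)}+\mathcal T_l\big(\kappa^{1/4}\varpi_l(\varrho,G\partial_t\theta^{(i)})\big).
\]
If $L_+\psi=g$, then $L_+\psi_t=g_t(1-\psi_t)$. Hence $\partial_t\theta^{(0)}-\omega^0\in O_\nu(\sigma_q^3)$. The operator $\partial_t\mathcal T_l$ maps $O_\nu(Y)$ to $O_\nu(\nu\tau Y)$, and $\nu\tau/P\le C\sigma$ by \eqref{par1}. By induction,
\[
\partial_t(\theta^{(i)}-\theta^{(i-1)})\in O_\nu(\sigma^i),\qquad1\le i\le M.
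\]
In particular, $G\partial_t\theta^{(i)}$ stays in the range allowed in Lemma~\ref{profile}. We take $\theta=\theta^{(M)}$ and $\omega=G\theta_t$. Near the support of $\varrho_l$,
\begin{equation}\label{eik}
L_+\theta_l=\kappa^{1/4}\varpi_l(\varrho,\omega)+O(\sigma^M/P),\qquad\nabla L_+\theta_l=O(\nu/P).
\end{equation}
Everywhere $\nabla\theta\in O_\nu(1)$. Differentiating the transport equations in $t$ gives $L_+\theta_t\in O_\nu(1/\tau)$, because $g_t$, $\tilde\chi_j'$ and $\nu/P$ are all $O(1/\tau)$. Hence $L_+\omega\in O_\nu(1/\tau)$.

\proofstep{The waves.} With $N=G^2/\Gamma$ we define
\[
\phi^+=a\lambda^{-2}\kappa^{-1/4}N\Phi,\qquad\pi_+=a\kappa^{-1/4}\Gamma^{-1}D^2\Phi,
\]
where $\Phi$ is evaluated at $y=y(x)$, $\vartheta=\lambda\theta$ and at the above $\varrho,\omega$. The functions $\phi^-,\pi_-$ are obtained from $A_-$ in the same way after reversing the direction of $x$. That is, we use $-y(x)$ and $-L_-$ in place of $y(x)$ and $L_+$, which is possible since $k_*$ is even. Because $\nu/\lambda+1/P\le C\ep$,
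\begin{equation}\label{pi}
\phi^\pm_{tt}=\pi_\pm+O(\ep a)\ \text{ everywhere},\qquad\phi^\pm_{xt}=\mp g\pi_\pm+O(\ep a)\ \text{ outside }\cE .
\end{equation}

Consider one term $a\lambda^{-2}We^{i\lambda S}$ of $\phi^+$, where
\[
S=n\cdot\theta,\qquad W=\kappa^{-1/4}\mathsf c(y(x),t,x),\qquad\mathsf c(y,t,x)=NC_n(y,\varrho,\omega).
\]
Let $w=L_+S$ and $\xi=n\cdot\omega$, so that $gS_t=\kappa^{1/2}\xi$. On the support of $W$, \eqref{eik} applies to every $l$ with $n_l\ne0$. At fixed $y$ we have $\mathsf c\in O_\nu(1)$ and $L_+\mathsf c\in O_\nu(1/\tau)$, and so $|\Box\mathsf c|\lesssim\nu/\tau+\nu|\kappa'|$ by \eqref{fact}. A direct computation gives
\begin{align*}
e^{-i\lambda S}\Box(We^{i\lambda S})={}&\lambda^2(2gS_tw-w^2)W-i\lambda S_t\big(2gL_+W+(L_-g)W\big)\\
&+i\lambda\big(2wW_x+(L_-w)W\big)+\Box W .
\end{align*}
In the second term the derivatives of $\kappa$ cancel, since
\[
2gL_+(\kappa^{-1/4})+\kappa^{-1/4}L_-g=\kappa^{1/4}L_-G=O(1/\tau).
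\]
Outside $\cE$ we have $y'=\lambda\kappa^{1/4}$, and derivatives in $y$ gain $1/P$. There, after division by $\lambda^2$, the right hand side equals $-2i\kappa^{1/2}\xi(\partial_y+in\cdot\varpi)\mathsf c$ up to an error
\[
\lesssim\frac1{\lambda\tau}+\frac1P\Big(\frac1P+\frac\nu\lambda+\sigma^M\Big)+\frac{\nu|\kappa'|+|\kappa''|}{\lambda^2}\lesssim\sigma^{-4}\ep a+\frac{\nu|\kappa'|+|\kappa''|}{\lambda^2}.
\]
We sum over $n$ and use \eqref{P2}. By our normalizations, $a^2\kappa^{1/2}N(D^2\Phi)^2=\Gamma g^2\pi_+^2$ and $a^2\kappa^{1/2}N|\varrho|^2=\Gamma gA_+$. Thus, outside $\cE$,
\begin{equation}\label{out}
\big|\Box\phi^\pm-\Gamma g^2\pi_\pm^2+\Gamma gA_\pm\big|\lesssim\sigma^{-4}\ep a^2+a\lambda^{-2}(\nu|\kappa'|+|\kappa''|).
\end{equation}

On $\cE$ a cruder estimate suffices. On the cores, $y''=0$ and $y'/\lambda=\kappa^{1/2}+O(\nu/\mu)$. On the rest of $\cE$, derivatives in $y$ are $O(1/P)$. In both cases
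\[
\phi^+_{xx}-kg^2\phi^+_{tt}=a\kappa^{3/4}N\big((\partial_y-D)^2-k_*D^2\big)\Phi+O(a\nu/\mu+a/P).
\]
By \eqref{P1} we conclude that
\begin{equation}\label{in}
|\phi^\pm_{xx}-kg^2\phi^\pm_{tt}|\lesssim\sigma^{-1}\ep a\quad\text{on }\cE .
\end{equation}

\proofstep{Interaction of the two families.} The product $2\Gamma g^2\pi_+\pi_-$ is a finite sum of terms $a^2We^{i\lambda(S^++S^-)}$. Here $S^\pm$ is a phase of $\phi^\pm$, and $W$ is a function of $y(x)$ and of variables of frequency $\nu$, as above. On the support of $W$, the phase $S=S^++S^-$ satisfies
\[
S_x^2-g^2S_t^2=-4g^2S_t^+S_t^-+O(1/P),
\]
and $S_t^\pm$ stay away from zero. Let $\phi^\times$ be the sum of the terms $a^2\lambda^{-2}We^{i\lambda S}/(4g^2S_t^+S_t^-)$. Then $\phi^\times\in O_\lambda(a^2/\lambda^2)$, and
\begin{equation}\label{cross}
\Box\phi^\times=2\Gamma g^2\pi_+\pi_-+O(\ep a^2)\quad\text{outside }\cE.
\end{equation}

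\proofstep{Spreading the error.} Put $f=\mathcal F(\phi^0+\phi^++\phi^-+\phi^\times)$. By \eqref{phi0} and \eqref{pi}--\eqref{cross},
\[
|f|\lesssim\sigma^{-4}\ep a^2+\sigma^{-1}\ep a\,1_\cE+a\lambda^{-2}(\nu|\kappa'|+|\kappa''|).
\]
This is large on the layers, but its averages are small. The set $\cE$ occupies a fraction at most $C/(\mu d)\le C\sigma^{-5}a$ of any interval $I$ of length $2d$. Together with \eqref{TV}, this gives
\[
\int_I\|f(\cdot,x)\|\,dx\lesssim d\,\sigma^{-6}\ep a^2 .
\]
We apply Lemma~\ref{solve}(b) to $-f$ at the scales $(\lambda,d)$, with the coefficient $k^{1/2}g=\kappa_{q+1}^{1/2}G$. Its hypotheses hold by \eqref{TV} at level $q+1$. We obtain $\phi^c$ with
\[
\phi^c_{xx}-kg^2\phi^c_{tt}=-f+O(\sigma^{-6}\ep a^2),\qquad\nabla\phi^c\in O_\lambda(\sigma^{-2}\ep a/\lambda).
\]
We take $\phi=\phi^0+\phi^++\phi^-+\phi^\times+\phi^c$. Then $\phi_{tt},\phi_{xt}\in O_\lambda(a)$. The term $\phi^c$ changes the quadratic part of $\mathcal F$ by $O(\sigma^{-2}\ep a^2)$. By \eqref{newr} and the first inequality in \eqref{par1},
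\[
r^{\rm new}=O(\delta).
\]

\proofstep{Energy balance.} We expand $H$ to second order in $p$ and use $v+\phi_{xx}-kV=kg^2\phi_{tt}+O(a^2)$, which follows from the bound for $r^{\rm new}$. The change of $(E,pu)$ is then
\[
\big((k-1)H,0\big)+\cM\phi+\big(\tfrac12(kg^2\phi_{tt}^2+\phi_{xt}^2),\,-\phi_{tt}\phi_{xt}\big)+O(a^3).
\]
The first term equals $\nabla^\perp(\cK'H/\kappa)+O(\ep a)1_\cE$. By \eqref{M} and \eqref{phi0}, $\cM\phi\equiv O(\ep a^2)+O(\ep a)1_\cE$. The third term is $O(a^2)$ on $\cE$. Outside $\cE$, by \eqref{pi}, it equals
\[
\big(g^2(\pi_+^2+\pi_-^2),\,g(\pi_+^2-\pi_-^2)\big)+O(\delta).
\]
In view of \eqref{prep3}, the new state satisfies \eqref{state} with a smooth field
\[
\tilde R=(1-1_\cE)\sum_\pm(A_\pm-g\pi_\pm^2)\,(g,\pm1)+O(\ep a)1_\cE+O(\delta).
\]

We claim that its mollification at scale $d$ satisfies $\tilde R_d=O(\delta)$. The term on $\cE$ contributes $O(\sigma^{-5}\ep a^2)$. Outside $\cE$, averaging \eqref{P2} in $\vartheta$ shows that the mean of $g\pi_\pm^2=a^2G\Gamma^{-2}(D^2\Phi)^2$ is $A_\pm+O(a^2\sigma^{M-1})$. Its other harmonics have phases $\lambda n\cdot\theta$ with $n\cdot\theta_t$ bounded away from zero, and their coefficients have time derivatives $O(a^2\nu)$. After one integration by parts in $t$, they contribute $O(a^2(\nu+1/d)/\lambda)=O(\ep a^2)$. This proves the claim.

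By \eqref{divR} for the new state, $\Div\tilde R=O(\delta a\lambda+1)=O(\delta/d)$, where we used $d\le\tau\le\delta$. Hence \eqref{reg}, at scale $d$, replaces $\tilde R$ by an equivalent field $R^{\rm new}=O(\delta)$.

Altogether the new state satisfies
\[
\|r^{\rm new}\|+\|R^{\rm new}\|\lesssim\sigma_q^3a_{q+2}^2,\qquad\|\nabla u\|+\|\nabla p\|\lesssim a\lambda\le\sigma^4/d,\qquad\|\nabla^M(v,u,p)\|\lesssim\lambda^M .
\]
Each of these bounds is smaller, by a fixed power of $\lambda_q$, than the one required of a good state of level $q+1$. For large $\lambda_0$ the implicit constants are absorbed, and the proof is complete.\qed

\end{document}
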